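# The approximability of distance-constrained vehicle routing is Θ(log log D)

Claude

*Autonomous unpublished manuscript*

**Abstract.** In distance-constrained vehicle routing, the clients of a metric space must be covered by as few tours from a depot as possible, each of length at most D. The best known approximation ratio in terms of D was O(log D / log log D), and the existence of a constant-factor approximation was a long-standing open problem. We give a polynomial-time O(log log D)-approximation and prove that this ratio is optimal up to a constant factor under the Exponential Time Hypothesis. We also prove that no constant-factor approximation exists unless P = NP, and that the configuration LP has integrality gap Θ(log log D).

## 1. Introduction

An instance of the distance-constrained vehicle routing problem (DVRP) consists of a depot r, a set of n clients, a symmetric integer metric c, and an integer D. We want the minimum number OPT of tours through r, each of length at most D, that cover all clients. The *configuration LP* gives nonnegative weights to these tours so that each client is covered with weight at least 1. Its minimum total weight is denoted LP.

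### Previous results

On trees, Nagarajan and Ravi [NR] gave a 2-approximation. Dufay, Mathieu and Zhou [DMZ] improved the ratio to 1.691…+ε, in time polynomial in n and D.

For general metrics, Nagarajan and Ravi obtained the ratio O(log min{n, D}). Friggstad and Swamy [FS] obtained O(min{OPT, log D / log log D}), together with the same bound on the integrality gap. They describe a constant-factor approximation as a long-standing open problem. To my knowledge these are the best previous bounds, and only constant lower bounds were known. For example, a ratio below 2 is NP-hard, since deciding whether one tour suffices is the TSP.

### New results

**Theorem 1 (algorithm).** A polynomial-time algorithm finds a solution with O(LP · log(2 + min{LP, log D})) tours. In particular, its ratio is O(log log D) and also O(log OPT).

**Theorem 2 (integrality gap).** For every m ≥ 2 there is an instance with OPT/LP = Ω(m), log n = O(m) and log log D = O(m). So the worst-case gap is Θ(log log D) in terms of D, and Θ(log n) in terms of n.

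**Theorem 3 (no constant factor).**

(a) For every sufficiently large fixed D, it is NP-hard to approximate DVRP within a factor Ω(log log D / log log log D).

(b) Unless NP has quasi-polynomial-time algorithms, no polynomial-time algorithm has ratio o(log n / log log n).

**Theorem 4 (tight hardness).** Unless SAT instances of size N can be solved in time $2^{N^{o(1)}}$, no polynomial-time algorithm has ratio o(log log D) or o(log OPT). In particular, this holds under the Exponential Time Hypothesis.

### Conventions

Put B = ⌊D/2⌋. A path or walk is *feasible* if it starts at r and has length at most B. The clients of a tour of length at most D are covered by two feasible paths, and every feasible path closes into a tour of length at most D. So the path and tour versions are within a factor 2 of each other, both integrally and fractionally. From now on, OPT and LP refer to paths.

Write d(v) = c(r,v), and call s(v) = B − d(v) the *slack* of v. The *regret* of a step from u to v is

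$$\operatorname{reg}(u,v)=c(u,v)+d(u)-d(v).$$

It lies in [0, 2c(u,v)] and satisfies the triangle inequality. The regret of a walk is the sum over its steps. A walk from r to v is feasible exactly when its regret is at most s(v).

The *density* of a subset is its relative size.

### Cited results

**(F1) Orienteering** [BCKLMM, CKP]. For some constant α, given nonnegative client weights, one can find in polynomial time a feasible path that collects at least 1/α of the maximum possible weight.

**(F2) Regret-bounded routing** [FS, Section 3]. Suppose the clients of a rooted symmetric metric have a fractional cover of total weight Y by rooted paths of regret at most 1. Then one can find in polynomial time an integral cover by O(Y) such paths.

**(F3) Expanders** (see [HLW]). There is a constant Δ such that, on any finite set, one can construct in polynomial time a Δ-regular multigraph whose nontrivial eigenvalues have absolute value at most Δ/8. Loops are allowed.

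**(F4) Label cover** (the PCP theorem and parallel repetition [R], in the regular form of [F]). An instance is a biregular bipartite graph (X,Y,E), an alphabet Σ, and maps $\pi_{xy}:\Sigma\to\Sigma$. A labeling σ of X ∪ Y satisfies the edge xy if $\pi_{xy}(\sigma(x))=\sigma(y)$. For ε < 1/2, a formula of size N can be mapped in time $N^{O(\log(1/\varepsilon))}$ to an instance whose degrees and alphabet size are $(1/\varepsilon)^{O(1)}$. If the formula is satisfiable, some labeling satisfies all edges. Otherwise, no labeling satisfies more than an ε fraction.

## 2. The algorithm

Clients with different slack tolerate different scales of regret, whereas (F2) handles only one scale. We assign a scale to each client and stack rescaled copies of the metric, so that a single call to (F2) handles all scales. The main step is the choice of scales in §2.2.

### 2.1 A multicover with few scales

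Let q = ⌈log₂ n⌉ + 1. We use the standard multiplicative weights method. Give each client weight 1. Repeatedly find a path by (F1) and halve the weights of its clients, until the total weight is at most $2^{-2q}$.

Some feasible path always collects a 1/LP fraction of the total weight, so each round multiplies the total by at most 1 − 1/(2α·LP). We obtain a multiset 𝒫 of O(q·LP) feasible paths that covers every client at least 2q times.

If v lies on a feasible path P, then the regret of P up to v plus the length of P after v is at most s(v). Hence reg(P) ≤ 2s(v). Let R(P) be the largest power of two, possibly 1/2, that is at most s(v) + 1/2 for every client v of P. Then

$$\operatorname{reg}(P)\le 4R(P).\tag{1}$$

Sort 𝒫 by R(P). Let $R_1<\dots<R_L$ be the distinct values that occur at positions q, 2q, 3q, …. Then L = O(min{LP, log(B+2)}).

For a client v, let z(v) be the largest j with $R_j\le s(v)+1/2$. It exists because all the paths through v, at least 2q of them, have R(P) ≤ s(v) + 1/2.

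Say that P *serves* v if v lies on P and $R(P)\le R_{z(v)}$. The paths with $R_{z(v)}<R(P)\le s(v)+1/2$ occupy consecutive positions, none a multiple of q, so there are fewer than q of them. Thus every client is served by at least q paths.

Put h = ⌊log₂ L⌋ + 1 and k = 3h + 1. Discard the paths that serve no client, and make k copies of each remaining path. Call these copies *strands*. There are M = O(hq·LP) strands, and each client is served by at least kq of them.

Each strand has a *label* in [L]. A copy of P starts with the least label j such that $R_j\ge R(P)$.

### 2.2 Choosing the scales

Let ν(j) be the exponent of 2 in j. For j < j′, let mid(j,j′) be the integer in [j,j′] that maximizes ν. Then

$$\nu(\operatorname{mid}(j,j'))\ge\frac{\nu(j)+\nu(j')+1}{2}.\tag{2}$$

This is clear if ν(j) ≠ ν(j′). Otherwise it holds because between two odd multiples of $2^{\nu(j)}$ lies an even multiple.

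Process the clients one at a time, in order of nonincreasing d(v). At v, consider the strands that serve v.

* If q of them have the same label, let θ(v) be that label.
* Otherwise call v *exceptional*. Take kq of these strands and sort them by label. Split them into q sequences according to position modulo q. Each sequence has strictly increasing labels $j_1<\dots<j_k$. On each sequence perform a *shift*: simultaneously replace $j_i$ by $\operatorname{mid}(j_i,j_{i+1})$ for all i < k.

Labels never decrease.

**Lemma 1.** We have θ(v) ≤ z(v) for every non-exceptional v. There are at most M shifts, and hence at most M/q exceptional clients.

*Proof.* We claim that when v is processed, every strand serving v has label at most z(v). Initial labels satisfy this by the definition of serving. A label assigned at an earlier client u is at most z(u) by induction, and z(u) ≤ z(v). This proves the first statement.

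The sum of ν(label) over all strands lies between 0 and Mh. By (2), each shift increases it by at least

$$\sum_{i<k}\frac{\nu(j_{i+1})-\nu(j_i)+1}{2}\ \ge\ \frac{k-1-h}{2}=h.\qquad∎$$

### 2.3 The stacked metric

Build a graph Ĝ with a root and a vertex (v,j) for each client v and each j ∈ [L]. Define the height

$$H(v,j)=d(v)/R_j+j(2B+1),$$

and give the root height 0. There are three kinds of edges:

* from the root to (v,j), of length H(v,j);
* from (u,j) to (v,j), of length $c(u,v)/R_j$;
* from (v,j) to (v,j+1), of length H(v,j+1) − H(v,j), which is at least 1.

Every edge is at least as long as the height difference of its ends, so H is the distance from the root. Regrets in Ĝ are therefore as follows. Leaving the root or moving up a layer has regret 0. Moving from (u,j) to (v,j) has regret $\operatorname{reg}(u,v)/R_j$. Moving down a layer or back to the root has regret at least 2.

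The *terminals* are the vertices (v,θ(v)) for non-exceptional v.

**Lemma 2.** A rooted walk in Ĝ that has regret at most 1 and ends at a terminal projects to a feasible walk.

*Proof.* Suppose the walk ends at (v,θ(v)). It never moves down, so its projection has regret at most $R_{\theta(v)}\le s(v)+1/2$. This regret is an integer, so it is at most s(v). ∎

**Lemma 3.** In the shortest-path metric of Ĝ, the terminals have a fractional cover of weight at most 26M/q by rooted paths of regret at most 1.

*Proof.* We cut the strands into pieces and reconnect the pieces.

*Cutting.* Divide the history of each strand into *pieces*, the maximal periods during which its label is constant. The clients of a piece are those served by the strand and processed during that period. A client at which the label changes belongs to both adjacent pieces.

Consider a piece of a copy of P. Let u be its last processed client and v its first, so that u minimizes d among its clients and v maximizes d. Let a and b be its first and last clients along P. Walk from u to a, along P to b, and then to v.

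Since d(u) ≤ d(a), we have reg(u,a) ≤ reg(a,u) ≤ reg(P). Similarly, reg(b,v) ≤ reg(v,b) ≤ reg(P). So the walk visits all clients of the piece and, by (1), has regret at most 12R(P).

Place this walk in layer j of Ĝ, where j is the label of the piece. Its regret there is at most $12R(P)/R_j$. For one strand, the values $R_j$ that occur are distinct powers of two, each at least R(P). Hence the pieces of all strands have total regret at most 24M.

*Reconnecting.* Consider a shift at v. Let $S_1,\dots,S_g$ be the strands whose labels it changes, in increasing order of old label. For a < g, the new label of $S_a$ is at most the old label of $S_{a+1}$. The walk of the new piece of $S_a$ ends at a copy of v, and the walk of the old piece of $S_{a+1}$ starts at a copy of v. Link the former to the latter by upward edges, which have zero regret.

Each piece has at most one incoming and one outgoing link. Every link leads to a piece that was opened earlier. So the links form disjoint chains. A shift creates g pieces and g − 1 links, so the number of chains is M plus the number of shifts, which is at most 2M.

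The periods of the pieces in one chain are consecutive and overlap only at exceptional clients. For a non-exceptional v, the q pieces with label θ(v) that contain v therefore lie in q different chains.

*Splitting.* As in [FS, Lemma 2.2], group the vertices of each chain by the integer part of the regret accumulated so far. Start each group directly from the root, and shortcut it to its terminals. This gives at most 2M + 24M paths of regret at most 1, which cover each terminal at least q times. Give each path weight 1/q. ∎

**Proof of Theorem 1.** Apply (F2) to the terminals of Ĝ. Expand the resulting paths into walks of Ĝ and project them. Add one direct path for each exceptional client. By Lemmas 1–3, this is a feasible solution with O(M/q) = O(h·LP) paths. Every step takes polynomial time. ∎

## 3. From a game to routing

All our lower bounds use the following game. Its nested phases are inspired by lower bounds for weighted k-server, in particular [GKP].

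A *tower* consists of:

* finite sets $W_1,\dots,W_m$ of *tracks*, with m ≥ 2 and $w_i=|W_i|$;
* for each i < m, an indexed family $\Phi_i$ of maps $W_i\to W_{i+1}$, called *phases*, all of whose fibers have size $w_i/w_{i+1}\ge2$;
* a set of *requests* (φ,ω), where $\omega\in W_1$ and $\varphi\in\Phi:=\Phi_1\times\dots\times\Phi_{m-1}$.

We call φ a *scenario*. The *trace* of (φ,ω) is given by $\omega_1=\omega$ and $\omega_{i+1}=\varphi_i(\omega_i)$.

A *strategy* chooses a set $S_i(\varphi_{<i})\subseteq W_i$ for every i and every prefix $\varphi_{<i}=(\varphi_1,\dots,\varphi_{i-1})$. It has *density p* if all these sets have density at most p. It *wins* if every request has $\omega_i\in S_i(\varphi_{<i})$ for some i.

Put $a_i=w_i/w_m$, $a_{m+1}=0$, $A=a_1$ and $T=A|\Phi|$.

**Lemma 4.** From a tower one can construct, in time polynomial in $w_1|\Phi|$, a routing instance with at most $w_1^3|\Phi|$ clients and the following properties.

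(a) If a strategy of density p wins, then $\mathrm{OPT}\le2A\lceil2pw_m\rceil$.

(b) $\mathrm{LP}\le4w_1/m$.

(c) If no strategy of density γ wins, where γ < 1, then $\mathrm{OPT}>\gamma w_1$.

There are two variants. Variant I has log log B = O(log T). Variant II has $\log\log B=O(\log w_1+\log\log T)$. In both, (a)–(c) still hold if the construction uses any larger B.

*Proof.* The instance consists of many copies of the game, placed at rapidly decreasing slack. A path that can afford more regret moves more freely, but it must stop earlier. As a result, one path plays different levels of the game in different copies.

*Times.* List the scenarios lexicographically and give each one A consecutive times in [T]. Give each request u a time t(u) belonging to its scenario, so that requests with the same scenario and the same $\omega_m$ get distinct times.

Write $u\prec_i v$ if t(u) < t(v) and the two requests either have different prefixes $\varphi_{<i}$ or have the same track $\omega_i$. Then $u\prec_i v$ implies $u\prec_{i+1}v$. The requests with a given prefix occupy an interval of time. Hence, in a sequence of $\prec_i$-steps, all requests with the same prefix $\varphi_{<i}$ have the same $\omega_i$.

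*Parameters.* In Variant I put ρ = 1 and $\psi(t)=3^{T-t}$. In Variant II put $\rho=w_1$ and ψ(t) = T + 1 − t. In both, put

$$F=A\rho T,\qquad Q=3F\psi(1),\qquad P_j=Q^{\rho j}/F,\qquad B=Q^{\rho(2A+1)}.$$

The stated bounds on B follow.

*The graph.* There are *zones* z = A+1, …, 2A. Zone z consists of the *rounds* e = ρz, …, ρz+ρ−1. Round e contains one client for each request u, with $s(u)=Q^e\psi(t(u))$. The edges are:

* from r to each client v, of length B − s(v);
* between clients u and v in different rounds, of length |s(u) − s(v)|;
* between clients $u\prec_i v$ in the same round of zone z, of length $s(u)-s(v)+P_{z-a_i+1}$.

We call the last summand the *penalty* of the edge. The metric is the shortest-path metric of this graph.

Put s(r) = B. Each edge is at least as long as the difference of s between its ends. So d(v) = B − s(v), and s is indeed the slack. An edge traversed towards smaller slack has regret equal to its penalty, or zero if it has none.

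*(a)* For each j ∈ [2A], create $\lceil2pw_m\rceil$ paths of *type* j. In zone z, level i is played by the types j with

$$a_{i+1}<z-j+1\le a_i.$$

There are at least $a_i/2$ such types, and hence at least $pw_i$ such paths.

In each round of the zone and for each prefix $\varphi_{<i}$, assign the tracks of $S_i(\varphi_{<i})$ to distinct paths playing level i. Each of these paths visits the requests that have this prefix and its assigned track. Since the strategy wins, every client is visited.

Each path visits its clients in order of decreasing slack. While playing level i in a round, it makes only $\prec_i$-steps. So a path of type j uses at most F edges, each with penalty at most $P_j$, and its regret is at most $Q^{\rho j}$. It visits only zones z ≥ j, where all slacks are at least $Q^{\rho j}$. Hence it is feasible.

*(b)* Apply the construction of (a) to the strategy $S_i=W_i$. This gives $4w_1$ paths, and every client is visited by m of them, one for each level. Give each path weight 1/m.

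*(c)* Suppose that $M\le\gamma w_1$ feasible walks in the graph cover all clients.

A feasible walk never steps from a client u to a vertex of slack at least 3s(u), because such a step is longer than s(u). In particular, it never returns to r or to a round of larger index.

Define the *type* of a walk as the largest j such that it uses an edge of penalty $P_j$, or as 1 if there is no such j. The penalty $P_j$ exceeds every slack in the zones below j. So a walk of type j visits only zones z ≥ j.

Let $M_j$ be the number of walks of type j. We choose a zone by the rising sun argument. Put

$$g(z)=\sum_{j\le z}M_j-zM/A.$$

For 0 ≤ z′ ≤ A we have g(z′) ≥ −M = g(2A). So g attains its minimum over {0,…,2A} at some zone z > A. For this z,

$$\sum_{j=z-a+1}^{z}M_j\le aM/A\qquad(1\le a\le A).\tag{3}$$

Next we find a round of zone z in which all walks move forward in time. In Variant I, a backward step at least triples the slack, so it is impossible. In Variant II, a backward step in round e has regret at least $2Q^e$. This exceeds all slacks in rounds of smaller index, so the walk ends in round e. Since M < ρ, some round of zone z contains no endpoint of a walk. Fix such a round.

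Define the *class* of a walk visiting this round as the largest i such that its type is at least $z-a_i+1$, or as 1 if there is no such i. A walk of class i makes only $\prec_i$-steps in the round. The number of walks of class i is at most $a_iM/A\le\gamma w_i$. This follows from (3) for i ≥ 2 and is trivial for i = 1.

Let $S_i(\varphi_{<i})$ consist of the tracks $\omega_i$ of the requests with prefix $\varphi_{<i}$ that walks of class i visit in this round. Each walk contributes at most one track to each set. This is a winning strategy of density γ, a contradiction. ∎

## 4. From layered graphs to towers

Fix $\delta=2^{-8}$ and γ = δ/8.

A *layered graph* has layers $U_1,\dots,U_m$ of *locations*. Between $U_i$ and $U_{i+1}$ there is a biregular bipartite multigraph, with degree $d_i^+\ge1$ on $U_i$ and degree $d_i^-\ge1$ on $U_{i+1}$. A *route* is a sequence of adjacent locations, one from each layer. The *cost* of the graph is

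$$\kappa=\sum_{i<m}\log_2(2d_i^+d_i^-).$$

We turn such a graph into a tower in which a strategy of density γ can do no more than delete a δ fraction of each layer.

**Lemma 5.** Let t be a power of two that divides n′. One can efficiently construct a family of $t^{O(1)}$ partitions of [n′] into parts of size t with the following property. For every set Z of density at most 1/4, a random part of a random partition lies inside Z with probability at most 1/t.

*Proof.* Split [n′] into two halves and join them by the bipartite double cover of an expander from (F3). Decompose this graph into Δ perfect matchings.

Suppose Z has density β ≤ 1/4. By the expander mixing lemma, the expected fraction of pairs of a random matching that lie inside Z is at most β² + β/8 ≤ β/2. For every matching, this fraction is at most β. So we may treat the pairs as new elements and repeat. After log₂ t rounds, the expected fraction is at most β/t. ∎

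**The tower of a layered graph.** Let $t_i$ be the least power of two that is at least $8d_i^-/\delta$. Put

$$n_m=1,\qquad n_i=t_id_i^+n_{i+1},\qquad W_i=U_i\times[n_i].$$

Number the edges leaving each $u\in U_i$ by $\mathbb Z_{d_i^+}$.

A phase in $\Phi_i$ consists of an offset $o\in\mathbb Z_{d_i^+}$ and a partition of $[n_i]$ from Lemma 5 with parts of size $t_i$. Index the parts by pairs $(j,b)\in\mathbb Z_{d_i^+}\times[n_{i+1}]$. The phase sends the tracks at u in part (j,b) to the track (u′,b), where u′ is the other end of edge j + o at u.

Thus every track in $W_{i+1}$ receives one part along each incoming edge, and every trace lies over a route. Both A and |Φ| are $2^{O(\kappa)}$.

For Theorem 4 we also let a phase carry a *tag* from a prescribed finite set. Tags do not affect the maps, but they enlarge Φ, and a strategy may depend on them.

**Lemma 6.** Against any strategy of density γ, one can successively determine

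$$\mathrm{Bad}_1,\ \varphi_1,\ \mathrm{Bad}_2,\ \dots,\ \varphi_{m-1},\ \mathrm{Bad}_m$$

such that:

* each $\mathrm{Bad}_i\subseteq U_i$ has density at most δ;
* over every route that avoids the sets $\mathrm{Bad}_i$ lies a trace of the scenario φ that avoids all the sets $S_i(\varphi_{<i})$.

The tag of $\varphi_i$ may be chosen arbitrarily after $\mathrm{Bad}_1,\dots,\mathrm{Bad}_i$ are known.

*Proof.* Call a track of level i *free* if both of the following hold:

1. It is not in $S_i(\varphi_{<i})$.
2. If i > 1, then along every incoming edge from a location outside $\mathrm{Bad}_{i-1}$ it receives a free track.

Let $\mathrm{Bad}_i$ be the set of locations at which more than a quarter of the tracks are not free. Then $\mathrm{Bad}_1$ has density at most 4γ ≤ δ.

Suppose level i is fixed, and consider an edge from $u\notin\mathrm{Bad}_i$ to u′. For a random phase and a random track at u′, the part received along this edge is a random part of a random partition. By Lemma 5, it contains no free track with probability at most $1/t_i$.

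Hence for some phase $\varphi_i$, the fraction of $W_{i+1}$ that violates condition 2 is at most $d_i^-/t_i\le\delta/8$. Whatever the tag, at most a δ/8 fraction violates condition 1. By Markov's inequality, $\mathrm{Bad}_{i+1}$ has density at most δ.

Given a route that avoids the bad sets, start with a free track at its last location and descend using condition 2. ∎

**Proof of Theorem 2.** Take the layered graph that is a single path with m locations, and make every pair (φ,ω) a request. Bad sets of density at most δ are empty, so by Lemma 6 no strategy of density γ wins.

Variant I of Lemma 4 gives $\mathrm{OPT}>\gamma w_1$ and $\mathrm{LP}\le4w_1/m$. Since $w_1$ and T are $2^{O(m)}$, both log n and log log B are O(m). The matching upper bounds follow from Theorem 1, because LP ≤ n. ∎

## 5. Hardness of approximation

### 5.1 Blocks

Our reductions need routes that stay at one variable for many layers. That variable may be deleted in some layers, so we provide detours through an expander.

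A *block* with base U, length ℓ and width G has ℓ layers, each a copy of U × [G]. Put an expander from (F3) on U and add a loop at each vertex. For every edge from u to u′, join (u,g) to all locations (u′,g′) of the next layer. The cost of the block is O(ℓ log(2G)). We write (u,i,g) for the location (u,g) in layer i, and say that it lies *above* u.

**Lemma 7.** Given bad sets of density at most δ in the layers of a block, one can *mark* at most a 1/32 fraction of its locations so that the following holds. Let u ∈ U, and take any nonempty set of unmarked locations above u, at most one per layer. Then some route through the block contains these locations, avoids the bad sets, and starts and ends above u.

In particular, some route through the block avoids the bad sets.

*Proof.* We use a closure argument of the kind familiar from fault-tolerant routing in expanders [LM].

For Z ⊆ U, let Γ(Z) be the set of vertices that send at least half of their Δ expander edges into Z. Suppose Z has density β ≤ 1/4. The fraction of a random vertex's edges that go into Z has mean β and variance at most β/64. By Chebyshev's inequality, Γ(Z) has density at most β/4.

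Let $C_i^0$ be the set of u such that all locations (u,i,g) are bad. Starting from these sets, iterate

$$C_i\leftarrow C_i^0\cup\Gamma(C_{i-1})\cup\Gamma(C_{i+1}),\qquad C_0=C_{\ell+1}=\varnothing,$$

until nothing changes. The sets only grow. By induction their densities are at most δ + δ/2 + δ/2 = 2δ.

*Claim.* If i ≤ j and $u\notin C_i\cup C_j$, then there is a walk in the base from u at layer i to u at layer j that avoids the sets $C_i,\dots,C_j$ at the corresponding layers.

If j ≤ i + 1, stay at u. Otherwise, fewer than half of the expander edges at u go into $C_{i+1}$, and fewer than half go into $C_{j-1}$. So u has a neighbor outside both sets. Apply induction to this neighbor between layers i + 1 and j − 1. This proves the claim.

Mark (u,i,g) if it is bad or if $u\in C_i\cup C_1\cup C_\ell$. The marked density is at most 7δ < 1/32. Given the prescribed locations, use the claim to connect layer 1, the prescribed layers, and layer ℓ. In each layer without a prescribed location, choose any g that gives a location that is not bad. ∎

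### 5.2 The common part of both reductions

Fix K ≥ 2 and take a label cover instance from (F4) with $\varepsilon=2^{-10}K^{-2}$. Its degrees and alphabet size are $K^{O(1)}$. We call the elements of X ∪ Y *variables*.

An *event* is a condition on the labels of some specified variables. We will attach an event to every location of a layered graph whose last layer has at least K locations. The events in layer i may depend on the tags in $\varphi_{<i}$. They must be *balanced*: for every labeling and every choice of tags, at most a 1/K fraction of the events in each layer hold.

Consider the variables mentioned by the events on a route. Call the route *forced* if every labeling of these variables that satisfies all edges among them makes at least one event on the route hold. This can be tested by enumeration.

Let the requests be the pairs (φ,ω) whose trace lies over a forced route, and apply Lemma 4.

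**Completeness.** Suppose some labeling satisfies all edges. Choose all tracks at the locations whose events hold. This is a winning strategy of density 1/K. Since $w_m\ge K$,

$$\mathrm{OPT}\le6w_1/K.\tag{4}$$

**Soundness.** Suppose that, however bad sets of density at most δ are revealed, we can choose the tags so that some forced route avoids them. Then Lemmas 6 and 4 give

$$\mathrm{OPT}>\gamma w_1.\tag{5}$$

The ratio between (5) and (4) is Ω(K). It remains to design layered graphs of small cost that have this soundness property whenever the formula is unsatisfiable. As in the set cover reductions [LY, F], we decode short lists of labels from the bad sets.

### 5.3 Proof of Theorem 3

Put ℓ = ⌈5K ln|Σ|⌉. We need functions $f_1,\dots,f_\ell:\Sigma\to[K]$ with the following property:

> For every a ∈ [K] and every I ⊆ [ℓ] with |I| ≥ ℓ/2, fewer than 4K labels σ satisfy $f_i(\sigma)\ne a$ for all i ∈ I.

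For random functions, the union bound on the failure probability is $K2^\ell|\Sigma|^{4K}e^{-2\ell}<1$. The method of conditional expectations finds suitable functions in time $2^{O(\ell)}$.

**Construction.** Use two blocks of length ℓ and width 1, with bases X × [K] and Y × [K]. For each xy ∈ E and a ∈ [K], join (x,a) in the last layer of the first block to (y,a) in the first layer of the second.

In layer i of either block, the event at (v,a) is $f_i(\sigma(v))=a$. These events are balanced. There are no tags, and κ = O(K log K).

**Soundness.** Mark locations in both blocks by Lemma 7. Call (v,a) *good* if at least half of the locations above it are unmarked. In each base, at most a 1/16 fraction is not good.

For a good (v,a), let Λ(v,a) be the set of labels that falsify all the unmarked events above it. Then |Λ(v,a)| < 4K.

Fix a, and label each variable by a random element of its list, if that list is defined and nonempty. Since no labeling satisfies more than an ε fraction of E, at most a 16K²ε < 1/2 fraction of the edges xy have good ends and

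$$\pi_{xy}(\Lambda(x,a))\cap\Lambda(y,a)\ne\varnothing.$$

Since 1/16 + 1/16 + 1/2 < 1, there are an edge xy and a value a such that both ends are good and this intersection is empty.

By Lemma 7, some route avoids the bad sets and contains all unmarked locations above (x,a) and (y,a). A labeling that falsifies all events on this route labels x and y from their lists, and so violates the edge xy. The route is therefore forced.

**Parameters.** Use Variant I of Lemma 4. Then log log B = O(K log K) and $n\le N^{O(\log K)}2^{O(K\log K)}$.

For (a), given a large fixed D, choose K = Θ(log log D / log log log D) so that B ≤ ⌊D/2⌋, and then raise B to ⌊D/2⌋. The reduction takes polynomial time and has gap Ω(K).

For (b), take K = ⌈log₂ N⌉. The reduction takes quasi-polynomial time, and log n = O(K log K). So the gap is Ω(log n / log log n). ∎

### 5.4 Proof of Theorem 4

We now use tags to reduce the cost from O(K log K) to O(K). Let K be a power of two with K = Θ(log² N).

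We use pairwise independent hash families whose range [ℓ] has size a power of two, at most K. For a domain Ω, take the affine maps over the smallest field of characteristic 2 with at least max{|Ω|, K} elements, and truncate their values. The size of such a family is a power of two, is at least K, and is O((|Ω|+K)²).

**Lemma 8.** Let ℋ be such a family with range [ℓ], and let Z ⊆ ℋ × [ℓ] have density at most 1/8. Call τ ∈ Ω *heavy* if $\Pr_{f\in\mathcal H}[(f,f(\tau))\in Z]>1/4$. Then at most 8ℓ elements are heavy.

*Proof.* Under the uniform measure on ℋ × [ℓ], the functions $\chi_\tau(f,a)=\ell\cdot\mathbf 1[f(\tau)=a]-1$ are pairwise orthogonal and have squared norm at most ℓ. For heavy τ, we have $\langle\mathbf 1_Z,\chi_\tau\rangle>1/8$. By Bessel's inequality, the number of heavy elements is at most $64\ell\,\|\mathbf 1_Z\|^2\le8\ell$. ∎

#### Construction

The graph is a sequence of blocks, in which the last layer of each block is completely joined to the first layer of the next. Routes through different blocks can therefore be chosen independently.

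There are two parts. Part II will eliminate all but O(K) labelings of a few chosen variables, and Part I will eliminate the remaining ones.

*Part I.* For each ℓ = K, K/2, …, 1, take 64 blocks of length ℓ and width K/ℓ. Their base is Y × ℋ, where ℋ hashes Σ to [K], identified with [ℓ] × [K/ℓ]. The event at ((y,f),i,g) is

$$f(\sigma(y))=(i,g).$$

These events are balanced. Let b = 64(log₂ K + 1) be the number of blocks in Part I.

*Part II.* A tag at the start of this part names variables $x_1,\dots,x_b\in X$. Write $\boldsymbol\sigma\in\Sigma^b$ for the tuple of their labels.

For each ℓ = K, K/2, …, 1, take one block of length ℓ and width 1. Its base is $[J_\ell]\times\mathcal H_\ell$, where $\mathcal H_\ell$ hashes $\Sigma^b$ to [ℓ], and

$$J_K=2,\qquad J_{\ell/2}=J_\ell|\mathcal H_\ell|/2.$$

The tag of the phase entering this block names sets $Z_1,\dots,Z_{J_\ell}\subseteq\Sigma^b$. We allow only tags such that

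$$\text{each tuple belongs to at most }(\ell/K)J_\ell\text{ of the sets }Z_u.\tag{6}$$

The event above (u,f) in layer i is

$$\boldsymbol\sigma\in Z_u\ \text{ and }\ f(\boldsymbol\sigma)=i.$$

By (6), these events are balanced.

#### Soundness

Assume the formula is unsatisfiable. After the bad sets of a block are revealed, mark its locations by Lemma 7. All routes below avoid the bad sets.

**Step 1: choosing $x_1,\dots,x_b$.** Consider block j of Part I. Call y ∈ Y *good* if at most 1/8 of its locations in this block are marked. At least 3/4 of Y is good.

For good y, let $E_y$ be the set of heavy labels given by Lemma 8, so $|E_y|\le8K$. For other y, put $E_y=\varnothing$. Define

$$\mu(x)=\max_{\tau\in\Sigma}\ \Pr_{y\sim x}[\pi_{xy}(\tau)\in E_y],$$

where y is a random neighbor of x.

Label each x by a maximizer, and each y by a random element of $E_y$ if there is one. This shows that the average of μ is at most 8Kε. So at most 1/4 of X has μ(x) ≥ 1/(32K). By biregularity, at most half of X has a majority of neighbors that are not good.

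We can therefore choose $x_j$ so that at least half of its neighbors are good and $\mu(x_j)<1/(32K)$. This gives:

> (∗) For any set of at most 16K labels, $x_j$ has a neighbor y, good in block j, such that $\pi_{x_jy}$ maps none of these labels into $E_y$.

**Step 2: Part II leaves at most 16K tuples.** A route *covers* a tuple if one of its events holds for that tuple.

On entering the block of length ℓ, we maintain sets $Z_u$ and $\Lambda_u$ for $u\in[J_\ell]$ such that:

* the sets $Z_u$ satisfy (6);
* $|\Lambda_u|\le16(K-\ell)$;
* for each u, some route through the earlier blocks of Part II covers all tuples outside $Z_u\cup\Lambda_u$.

Initially $Z_u=\Sigma^b$ and $\Lambda_u=\varnothing$. We announce the sets $Z_u$ as the tag.

Suppose ℓ ≥ 2. Once the block is marked, choose $J_\ell/2$ indices u such that at most 1/8 of the locations with index u are marked. For each chosen u, add its at most 8ℓ heavy tuples to $\Lambda_u$.

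The new indices are the pairs (u,f) with u chosen and $f\in\mathcal H_\ell$. The pair (u,f) inherits $\Lambda_u$, and

$$Z_{(u,f)}=\{\tau\in Z_u\setminus\Lambda_u:\ \text{the location above }(u,f)\text{ in layer }f(\tau)\text{ is marked}\}.$$

Extend the route of u through all unmarked locations above (u,f), or by any route avoiding the bad sets if there are none. The extended route covers every tuple outside $Z_{(u,f)}\cup\Lambda_u$.

Tuples outside $\Lambda_u$ are not heavy for u. So each tuple lies in at most

$$(\ell/K)J_\ell\cdot|\mathcal H_\ell|/4=\frac{\ell}{2K}J_{\ell/2}$$

of the new sets. The invariant is preserved.

When ℓ = 1, any unmarked location covers its entire set $Z_u$. We obtain a route through Part II that covers all tuples outside a set Λ with |Λ| ≤ 16K.

**Step 3: Part I eliminates Λ.** We now choose the route through Part I, block by block. Lemma 6 allows this choice to be made last.

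Consider block j, of length ℓ. Apply (∗) to the j-th coordinates of the tuples in Λ, and let y be the neighbor obtained. For f ∈ ℋ, each τ ∈ Λ determines the location ((y,f),i,g) with

$$(i,g)=f(\pi_{x_jy}(\tau_j)).$$

If the route contains this location, then τ is *eliminated*: every labeling with $\boldsymbol\sigma=\tau$ that satisfies the edge $x_jy$ makes an event on the route hold.

Suppose at least ⌈ℓ/2⌉ tuples of Λ remain. Select ⌈ℓ/2⌉ of them and choose f at random. For each selected tuple:

* its location is marked with probability at most 1/4, because its projected label is not heavy;
* it shares its layer with a selected tuple that has a different projected label with probability at most 1/2, by pairwise independence.

So for some f, at least a quarter of the selected tuples avoid both problems. Their locations are unmarked, and there is at most one of them per layer. By Lemma 7, one route through the block eliminates all these tuples. They number at least ℓ/8, and at least one. If fewer than ⌈ℓ/2⌉ tuples remain, use any route through the block that avoids the bad sets.

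Hence the 64 blocks of length ℓ reduce the number of remaining tuples from at most 16ℓ to at most 8ℓ. The 64 blocks of length 1 reduce it from at most 16 to zero.

Every tuple is now covered in Part II or eliminated in Part I. So the combined route is forced, and (5) holds.

#### Parameters

The blocks have total cost

$$O\Big(\sum_{\ell=K,K/2,\dots,1}\ell\log(2K/\ell)\Big)=O(K).$$

Layers have size $N^{O(\log K)}$ in Part I and $2^{O(\log^3K)}$ in Part II. Since log N = O(√K), the O(log K) complete joins also cost O(K) in total. Hence κ = O(K) and $w_1=2^{O(K)}$.

Including all tags, $|\Phi|\le2^{2^{O(\log^3K)}}$. Variant II of Lemma 4 therefore gives

$$\log\log B=O(K).$$

In the satisfiable case, (4) also gives log OPT = O(K). The reduction, including the tests for forced routes, takes time

$$2^{2^{O(\log^3K)}}=2^{N^{o(1)}}.$$

On the instances that come from satisfiable formulas, an algorithm with ratio o(log log D) or o(log OPT) has ratio o(K). For large N it therefore distinguishes (4) from (5). If it runs in polynomial time, it decides SAT in time $2^{N^{o(1)}}$. ∎

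## 6. Remaining questions

The bounds in terms of D and OPT are tight up to constant factors under the hypothesis of Theorem 4. Assuming only P ≠ NP, a factor log log log D remains. In terms of n, the approximability lies between Ω(log n / log log n) and O(log n). These results concern general metrics and do not improve the ratio of [DMZ] on trees.

## References

[BCKLMM] A. Blum, S. Chawla, D. Karger, T. Lane, A. Meyerson, M. Minkoff. Approximation algorithms for orienteering and discounted-reward TSP. *SIAM J. Comput.*, 2007.

[CKP] C. Chekuri, N. Korula, M. Pál. Improved algorithms for orienteering and related problems. *ACM Trans. Algorithms*, 2012.

[DMZ] M. Dufay, C. Mathieu, H. Zhou. An approximation algorithm for distance-constrained vehicle routing on trees. STACS 2023. arXiv:2210.03811.

[F] U. Feige. A threshold of ln n for approximating set cover. *J. ACM*, 1998.

[FS] Z. Friggstad, C. Swamy. Approximation algorithms for regret-bounded vehicle routing and applications to distance-constrained vehicle routing. STOC 2014. arXiv:1311.6024.

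[GKP] A. Gupta, A. Kumar, D. Panigrahi. Efficient algorithms and hardness results for the weighted k-server problem. APPROX 2023. arXiv:2307.11913.

[HLW] S. Hoory, N. Linial, A. Wigderson. Expander graphs and their applications. *Bull. AMS*, 2006.

[LM] F. T. Leighton, B. Maggs. Fast algorithms for routing around faults in multibutterflies and randomly-wired splitter networks. *IEEE Trans. Computers*, 1992.

[LY] C. Lund, M. Yannakakis. On the hardness of approximating minimization problems. *J. ACM*, 1994.

[NR] V. Nagarajan, R. Ravi. Approximation algorithms for distance constrained vehicle routing problems. *Networks*, 2012.

[R] R. Raz. A parallel repetition theorem. *SIAM J. Comput.*, 1998.
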